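\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\kk}{\mathbf k}
\newcommand{\K}{\mathbf K}
\newcommand{\X}{\mathbf X}
\newcommand{\HH}{\mathbf H}
\newcommand{\M}{\mathbf M}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbf G_{\mathbf m}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\Mbar}{\overline{\mathscr M}}
\newcommand{\Wexp}{W^{\mathrm{exp}}}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
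\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Limit pluricanonical series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limits of the $m$-canonical series, for every $m\ge1$, along generic smoothings of stable curves with arbitrary dual graph. The valuations of the Pl\"ucker coordinates are given by a closed formula, the minimum cost of a flow on the dual graph, and the limit series are cut out by explicit linear equations. For $m\ge2$, both involve a contribution from the subcurves of genus one. We deduce the limits of Weierstrass points of every order, and decide which tropical pluricanonical divisors lift to a generic curve with given skeleton. We construct a toroidal modification of the moduli of stable curves on each of whose strata the limit series are generically defined, which proves a form of a conjecture of Amini, Esteves and Garcez. Their description of the case $m=1$ was stated for all smoothings; we show that it fails for special ones.
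\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Fix an integer $m\ge1$ and a stable curve $X$ of genus $g\ge2$ over an algebraically closed field $\kk$ of characteristic zero. This paper is about the following problem.

\begin{problem}
Determine the limits of the spaces of $m$-canonical differentials, and of their Weierstrass points, along families of smooth curves degenerating to $X$.
\end{problem}

For $g\ge3$, the powers of the canonical bundle are the only line bundles on the generic curve of genus $g$~\cite{AC}. The problem thus concerns all the complete linear series that are attached to every curve at once.

Theorems~\ref{thm:cost} and~\ref{thm:char} solve it for every $m$, every dual graph, and every choice of components and of singularity degrees. The only hypothesis is that the positions of the nodes and the leading coefficients of the smoothing be generic. The first theorem computes the valuations of all Pl\"ucker coordinates of the series by a minimum-cost flow. This identifies the twists that carry the essential limits. The second gives equations for these limits. Theorem~\ref{thm:fan} then organizes the answer over a compactification of the moduli of curves.

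\medskip

For $m=1$, Eisenbud and Harris treated curves of compact type and asked what happens for the other stable curves~\cite{EH86,EH87}. Esteves and Medeiros settled the case of two components meeting at general points~\cite{EM}, and Esteves and Salehyan that of regular smoothings of curves whose components meet pairwise~\cite{ES}. Amini, Esteves and Garcez~\cite{AEG} took up arbitrary dual graphs. They saw that the global residue conditions of~\cite{BCGGM18} are the missing equations, and they described the limits through polymatroids. For $m\ge2$, Cukierman and Fong computed the class of the Weierstrass divisor~\cite{CF}, which involves the boundary in codimension one. We know of no earlier description of the limit series for arbitrary dual graphs when $m\ge2$.

The description in~\cite{AEG} is asserted for \emph{every} smoothing of a curve whose nodes are in general position. In that generality it is false, already in genus three; see Section~\ref{sec:counter}. For $m=1$, our Theorem~\ref{thm:char} is their description, proved under a hypothesis that includes the smoothing. We do not describe the limits along special smoothings, for which we obtain only inequalities.

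\medskip

The proofs rest on three observations.

\smallskip
$\bullet$ A limit taken along the tropicalization of an actual differential has no base point at the nodes. Each generic vanishing or gluing condition then lowers the dimension by exactly one, and no rank of a projection has to be computed beforehand. The plan of imposing these conditions on a larger space comes from~\cite{AEG}.

\smallskip
$\bullet$ For $m\ge2$, the only obstructions come from metric balls of genus one in the skeleton. Each ball gives a single equation, and this equation is linear.

\smallskip
$\bullet$ Expanding the determinant of the resulting linear system produces a flow on the graph. An elementary duality inequality shows that this flow has minimum cost.

\subsection{Tropicalization and limit series}\label{sec:setup}
Let $\K=\kk((t^{\R}))$ be the field of Hahn series, with valuation $\val$. It is algebraically closed and spherically complete, and it contains $\kk((t))$. A \emph{smoothing} of $X$ is a smooth proper curve $\X$ over $\K$ with stable reduction $X$.

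Let $G=(V,E)$ be the dual graph, $C_v$ the normalization of the component $v$, and $g_v$ its genus. Write $\E$ for the set of arrows (oriented edges), $\E_v$ for those with tail $v$, and $\bar a$ for the reverse of $a$. Each $a\in\E_v$ marks a point $p^a\in C_v$. The node of an edge $e=\{a,\bar a\}$ is the reduction of an open annulus with coordinates
\[
z_az_{\bar a}=t^{\ell_e},
\]
where $z_a$ reduces to a local parameter at $p^a$. The lengths $\ell_e$ turn $G$ into a metric graph $\Gamma$, the skeleton of $\X$. Its canonical divisor is $\kappa=\sum_v(2g_v-2+|\E_v|)\,v$. We subdivide $G$ freely, replacing $X$ by the corresponding semistable reduction.

The tangent vectors dual to $z_a$ and $z_{\bar a}$ define a nonzero element $\rho_e\in T_{p^a}\otimes T_{p^{\bar a}}$, the \emph{leading coefficient} of the smoothing at $e$. It does not depend on the coordinates. We call the points $p^a$ and the elements $\rho_e$ the \emph{first-order data} of $\X$. For given curves $C_v$, they range over an irreducible variety of dimension $3|E|$.

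\begin{defi}
The smoothing is \emph{generic} if, possibly after enlarging $\kk$, the curves $C_v$ are defined over an algebraically closed subfield $\kk_0$ over which the first-order data are a generic point of this variety.
\end{defi}

No condition is put on the curves $C_v$, on the lengths, or on higher-order terms. Over $\mathbb C$, the first-order data only have to avoid countably many proper subvarieties.

Put $\HH=H^0(\X,\omega^{\otimes m})$ and $n=\dim\HH$. A nonzero $\sigma\in\HH$ has a tropicalization $\trop\sigma\colon\Gamma\to\R$. Its value at $v$ is the valuation of $\sigma$ along $C_v$, as a section of the $m$-th power of the relative dualizing sheaf. It is a \emph{rational function}: continuous and piecewise affine, with integer slopes. For $h\colon V\to\R$, put
\[
\M_h=\{\sigma\in\HH\mid \trop\sigma(v)\ge h(v)\text{ for all }v\in V\}.
\]
Reducing $t^{-h(v)}\sigma$ on each $C_v$ maps $\M_h$ onto an $n$-dimensional space $W_h$ of tuples of meromorphic $m$-differentials. The spaces $W_h$ are the \emph{limit $m$-canonical series}.

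Let $\sigma_1,\dots,\sigma_n$ be a basis of $\M_0$ over the valuation ring. For an effective divisor $\alpha=v_1+\dots+v_n$ on $\Gamma$, define the \emph{Pl\"ucker valuation}
\[
\tau(\alpha)=\min\ \val\det\bigl(\sigma_i(q_j)\bigr).
\]
Here $q_j$ runs over the points of $\X$ that reduce to smooth points of $X$ on $C_{v_j}$, and sections are evaluated in local generators of the sheaf. With $\langle\alpha,h\rangle=\sum_v\alpha(v)h(v)$, let $\cB_h$ be the set of those $\alpha$ supported on $V$ that maximize $\langle\alpha,h\rangle-\tau(\alpha)$. The convex hulls $P_h$ of the sets $\cB_h$ form the tiling of a simplex by polymatroids introduced in~\cite{AE}. The $W_h$ with $P_h$ of full dimension form the \emph{fundamental collection}, which generates all the other limits~\cite[Thm.~9.6]{AE}.

\subsection{Flows and their costs}
A \emph{flow} is a function $f\colon\E\to\R$ with $f(\bar a)=-f(a)$. Its divergence is the divisor $\partial f$ with $\partial f(v)=\sum_{a\in\E_v}f(a)$. We write $f_e$ when the orientation does not matter. Let $\alpha$ be effective of degree $n$ and supported on $V$.

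Suppose first that $m=1$. A \emph{break divisor}~\cite{MZ,ABKS} is a divisor $\sum_vg_vv+\sum_{e\notin T}v_e$, where $T$ is a spanning tree and $v_e$ is an end of $e$. Define
\begin{equation}\label{eq:delta1}
\delta(\alpha)=\min\Bigl\{\sum_{e}\ell_e\frac{|f_e|(|f_e|+1)}2\ \Big|\ f\text{ has values in }\Z,\ \ \alpha+\partial f\text{ is a break divisor}\Bigr\}.
\end{equation}

Suppose now that $m\ge2$, and put $\mu=m-\frac12$. A \emph{core} is a vertex of genus one, or a circuit all of whose vertices have genus zero. For a core $Z$, let $B(Z,r)$ be the set of points at distance less than $r$ from $Z$. Its genus is its first Betti number plus the genera of its vertices. When this genus is one, the ball consists of $Z$ and trees growing out of $Z$. The \emph{defect} $d_Z(f)$ of a flow is the largest $r>0$ such that $B(Z,r)$ has genus one and $f$ equals $\mu$ on $B(Z,r)\smallsetminus Z$, in the direction away from $Z$. It is zero if there is no such $r$. Define
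\begin{equation}\label{eq:delta2}
\delta(\alpha)=\min\Bigl\{\sum_{e}\ell_e\frac{f_e^2-\frac14}2+\sum_{Z}d_Z(f)\ \Big|\ f\text{ has values in }\Z+\tfrac12,\ \ \partial f=\mu\kappa-\alpha\Bigr\}.
\end{equation}
In both cases, we call the expression being minimized the \emph{cost} of $f$.

\begin{thm}[Cost formula]\label{thm:cost}
For a generic smoothing and every $m\ge1$, we have $\tau(\alpha)=\delta(\alpha)$ for every effective divisor $\alpha$ of degree $n$ on $\Gamma$.
\end{thm}

\begin{example}
Let $\Gamma$ have two vertices of genus zero joined by three edges. Let $x$ lie on an edge of length $\ell$, at distance $y\le\ell/2$ from a vertex. For $m=1$ we find $\delta(2x)=y$. For $m=2$, the cheapest flow that brings $\frac52$ and $\frac12$ to $x$ from the two sides costs $3y$. The cheapest one that brings $\frac32$ from each side costs $\ell+y$, where $y$ is the defect of the circuit formed by the other two edges. Hence $\delta(3x)=3y$, in agreement with $H^0(\omega^{\otimes2})=\operatorname{Sym}^2H^0(\omega)$. Without the defect, the formula would be wrong for $y>\ell/3$.
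\end{example}

\subsection{Characterization of the limits}\label{sec:introchar}
Let $h$ be a rational function on $\Gamma$. We call it \emph{realizable} if $h=\trop\sigma$ for some $\sigma\in\HH$. If $m\ge2$, for each core $Z$ let $r_Z(h)$ be the largest $r>0$ such that $B(Z,r)$ has genus one and $h-m\dist(Z,\cdot)$ is constant on it, or zero if there is none. The nonempty sets $B_Z=B(Z,r_Z(h))$ are the \emph{balls} of $h$. If $m=1$, there are no balls.

Subdivide so that $G$ is \emph{adapted} to $h$: it has no loops, $h$ is affine on each edge, and the boundary points of the balls are vertices. Let $s(a)$ be the slope of $h$ along $a$. An edge is \emph{horizontal} if its slope is zero, and \emph{vertical} otherwise. Put
\[
L_{h,v}=\omega_{C_v}^{\otimes m}\Bigl(\sum_{a\in\E_v}\bigl(m-s(a)\bigr)p^a\Bigr).
\]
For a section of $L_{h,v}$, let $x_a$ be its coefficient of $z_a^{s(a)}(dz_a/z_a)^m$. The \emph{gluing conditions} are
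\begin{equation}\label{eq:glue}
x_a=(-1)^mx_{\bar a}\qquad\text{for all }a\in\E.
\end{equation}

We add \emph{residue conditions}. For $m=1$, consider the $\K$-valued flows $c$ with $\partial c=0$ and $\val c(a)\ge h(v)$ for all $v$ and all $a\in\E_v$. The reductions of the tuples $(t^{-h(v)}c(a))_{v,\,a\in\E_v}$ form a subspace $\cG_h\subseteq\kk^{\E}$, and we require
\begin{equation}\label{eq:res1}
(\res_{p^a}\sigma)_{a\in\E}\in\cG_h .
\end{equation}
These are the residue conditions of~\cite{BCGGM18,AEG}, written in the form we will use.

For $m\ge2$ and a ball $B_Z$, let $A_Z$ be the set of arrows that enter $B_Z$ from its boundary. Up to a scalar, there is a unique nonzero tuple $\bar\eta$ of $1$-forms on the components in $B_Z$ which satisfies the above pole bounds and gluing conditions for weight one and the function $\dist(Z,\cdot)$. Indeed, it must generate the dualizing sheaf of the genus one subcurve $Z$, and have a single double pole on each of the other components. For $a\in A_Z$, put $c_a=-x_{\bar a}(\bar\eta)\ne0$. A section of $L_{h,v}$ expands at $p^a$ as $(x_az_a^{-2m}+u_az_a^{1-2m}+\cdots)\,dz_a^m$, and we require
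\begin{equation}\label{eq:res2}
\sum_{a\in A_Z}c_a^{1-m}u_a=0\qquad\text{for every ball }B_Z.
\end{equation}

Let $\Wexp_h\subseteq\bigoplus_vH^0(C_v,L_{h,v})$ be the space defined by the gluing and residue conditions.

\begin{thm}[Characterization of the limits]\label{thm:char}
For a generic smoothing, $W_h=\Wexp_h$ for every realizable $h$.

Moreover, let $h\colon V\to\R$ index a member of the fundamental collection, and let $\alpha\in\cB_h$. Then
\begin{equation}\label{eq:hhat}
\hat h(x)=\min_{v\in\supp\alpha}\bigl(h(v)+\delta(\alpha-v+x)-\delta(\alpha)\bigr)
\end{equation}
is a realizable extension of $h$ to $\Gamma$, and $\Wexp_{\hat h}$ projects isomorphically onto $W_h$.
\end{thm}

\subsection{The fan and the compactification}
Let $G$ be a stable graph, and write $\delta(\alpha;\ell)$ to show the dependence on the lengths. We will see that it is concave and piecewise linear in $\ell\in\R^E_{\ge0}$. Take the common refinement of the domains of linearity of these functions, for $\alpha$ supported on $V$, and subdivide it according to the tiling defined by $\delta(\,\cdot\,;\ell)$. Call the resulting fan $\Sigma(G)$.

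\begin{thm}\label{thm:fan}
Fix $g\ge2$ and $m\ge1$. Below, divisors are supported on the vertices of the stable graph.
\begin{enumerate}
\item The fans $\Sigma(G)$ glue to a rational subdivision $\Sigma$ of the moduli space of tropical curves. It defines a toroidal modification $\Mbar_g^{\Sigma}\to\Mbar_g$.
\item Every smoothing satisfies $\tau\ge\delta$.
\item Each stratum of $\Mbar_g^\Sigma$ has a dense open subset with the following property. A smoothing whose limit lies in it satisfies $\tau=\delta$, and its fundamental collection depends only on that limit point, up to the action of $\Gm^V$ on each member.
\end{enumerate}
In particular, if $G$ is trivalent with vertices of genus zero and $\ell$ avoids finitely many rational hyperplanes, then $\tau=\delta$ for \emph{every} curve with skeleton $(G,\ell)$.
\end{thm}

It is conjectured in~\cite[\S1.1]{AEG} that the fans constructed there come from a compactification of the moduli of curves over which the limit canonical series are defined. Theorem~\ref{thm:fan} proves this in the following form, for all $m$: we use the fan determined by the limit series themselves, and the conclusion holds on a dense open subset of each stratum. The example in Section~\ref{sec:counter} shows that passing to an open subset is necessary.

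\subsection{Applications}
The Weierstrass points of order $m$ are the zeros of the Wronskian of $\HH$, a section of $\omega^{\otimes N}$ with $N=mn+\binom n2$. For a rational function $F$, let $\dv F$ be the divisor whose coefficient at a point is the sum of the incoming slopes of $F$.

\begin{cor}\label{cor:W}
For a generic smoothing, the Weierstrass divisor of order $m$ tropicalizes to
\[
N\kappa+\dv F,\qquad\text{where }F(x)=\delta(n\,x).
\]
Its limit on $X$ has at each node the multiplicity given by the degree of this divisor on the corresponding open edge. On $C_v$, away from the nodes, the limit is the ramification divisor of the projection of $W_h$ to $C_v$, for any $h$ with $nv\in\cB_h$.
\end{cor}

\begin{cor}\label{cor:lift}
For a generic smoothing, a divisor $m\kappa+\dv h$ on $\Gamma$ lifts to an effective $m$-canonical divisor on $\X$ if and only if $h$ is a minimum of finitely many functions $x\mapsto b+\delta(\gamma+x)$, with $b\in\R$ and $\gamma$ effective of degree $n-1$.
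\end{cor}

\subsection{Related work}
The tilings are due to Amini and Esteves~\cite{AE}; we rederive the little we need of their theory. The quadratic term in~\eqref{eq:delta2} is a form of the tropical theta function of Mikhalkin and Zharkov~\cite{MZ}.

Condition~\eqref{eq:res2} is a linear counterpart, in genus one, of the global $k$-residue condition of~\cite{BCGGM19}. Balls around a genus one core appear in Speyer's well-spacedness condition~\cite{Spe} and in the contractions to elliptic singularities of Ranganathan, Santos-Parker and Wise~\cite{RSW}. Neff and Wise~\cite{NW} describe these contractions by a residue condition close to ours.

Amini, Gierczak and Richman~\cite{AGR} count the Weierstrass points that specialize to each component of the tropical Weierstrass locus, and express their positions through the slopes of $\trop\HH$. Corollary~\ref{cor:W} finds these positions from $\Gamma$ alone. M\"oller, Ulirsch and Werner~\cite{MUW} for $m=1$, and R\"ohrle and Schwab~\cite{RS} for all $m$, decide which divisors lift to \emph{some} curve with skeleton $\Gamma$. Corollary~\ref{cor:lift} concerns a single curve.

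\section{Graphs}

We prove the combinatorial half of the cost formula.

\subsection{Subdivisions}

\begin{lemma}\label{lem:sub}
The number $\delta(\alpha)$ does not change when $G$ is subdivided. The minimum of $\delta$ over the divisors supported on $V$ is zero.
\end{lemma}

\begin{proof}
Insert a vertex $w$ in an edge $e$. If $m\ge2$, the admissible flows and their costs are unchanged. If $m=1$, break divisors of $G$ remain break divisors. Any new one has a single chip at $w$, and becomes a break divisor of $G$ when this chip is moved to either end of $e$. The flow takes two consecutive values on the two parts of $e$. Moving the chip to the appropriate end extends the cheaper value to all of $e$. This proves the first assertion.

Clearly $\delta\ge0$. For $m=1$, it vanishes on break divisors. For $m\ge2$, take any flow with values $\pm\frac12$ on the stable graph. Its cost is zero, because $\mu>\frac12$. The divisor $\alpha=\mu\kappa-\partial f$ is integral, and $\alpha(v)\ge\frac32\kappa(v)-\frac12|\E_v|\ge0$ by stability.
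\end{proof}

\subsection{Duality}
Let $G$ be adapted to a rational function $h$. The balls of $h$ are pairwise disjoint. Indeed, from a point of $B_Z\smallsetminus Z$ there is only one direction in which $h$ decreases. Following it leads to $Z$, which is a connected component of a level set of $h$. Put
\[
\Phi(h)=\begin{cases}
\displaystyle\sum_e\ell_e\frac{|s_e|(|s_e|-1)}2+\max_{\beta}\langle\beta,h\rangle&\text{if }m=1,\\[3mm]
\displaystyle\sum_e\ell_e\frac{s_e^2}2+\mu\langle\kappa,h\rangle-\sum_Zr_Z(h)&\text{if }m\ge2,
\end{cases}
\]
where $\beta$ runs over the break divisors.

\begin{prop}\label{prop:dual}
We have $\delta(\alpha)\ge\langle\alpha,h\rangle-\Phi(h)$. Equality holds if there is a flow $f$, admissible in~\eqref{eq:delta1} or~\eqref{eq:delta2}, with the following properties.
\begin{enumerate}
\item For $m=1$: $f$ vanishes on horizontal edges, $f(a)\in\{s(a)-1,s(a)\}$ whenever $s(a)>0$, and $\alpha+\partial f$ maximizes $\langle\,\cdot\,,h\rangle$ among break divisors.
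\item For $m\ge2$: with $\varepsilon_e=\frac12\bigl((f_e-s_e)^2-\frac14\bigr)$, we have $\sum_e\ell_e\varepsilon_e+\sum_Zd_Z(f)\le\sum_Zr_Z(h)$.
\end{enumerate}
\end{prop}

\begin{proof}
Summation by parts gives $\sum_e\ell_es_ef_e=-\langle\partial f,h\rangle$. For $m=1$, combine this with the inequality
\[
\tfrac12|f|(|f|+1)\ge sf-\tfrac12|s|(|s|-1)\qquad(f,s\in\Z),
\]
which is an equality in the cases listed in (1).

For $m\ge2$, it shows that the cost of $f$ equals
\[
\langle\alpha,h\rangle-\Phi(h)+\sum_e\ell_e\varepsilon_e+\sum_Z\bigl(d_Z(f)-r_Z(h)\bigr).
\]
Each $\varepsilon_e$ is a nonnegative integer, which vanishes exactly when $f_e=s_e\pm\frac12$. Since the balls are disjoint, it is enough to prove that the edges of $B_Z$ contribute at least $r_Z(h)-d_Z(f)$ to $\sum\ell_e\varepsilon_e$.

Take $y$ with $d_Z(f)<y<r_Z(h)$ such that the boundary of $B=B(Z,y)$ contains no vertex, and let $k$ be the number of its points. Since $B$ has genus one, $\kappa$ has degree $k$ on $B$. So the total flow out of $B$ is $\mu k-\alpha(B)$. Suppose that $f=\mu$ at all $k$ points. Then $\alpha(B)=0$, and the equation $\partial f=\mu\kappa$ on the trees forces $f=\mu$ on $B\smallsetminus Z$. This contradicts $y>d_Z(f)$. Hence the outward flow is at most $\mu-1$ at one of the $k$ points. The slope there is $m$, so $\varepsilon\ge1$. Integrating over $y$ finishes the proof.
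\end{proof}

\section{Tropicalization}

In this section the smoothing is arbitrary, except in Lemma~\ref{lem:gen}.

\subsection{Reductions of differentials}\label{sec:red}
Let $G$ be adapted to $h$, and let $a$ be an arrow with tail $v$, on the edge $e$. On the annulus of $e$, expand
\begin{equation}\label{eq:laurent}
\sigma=t^{h(v)}\sum_{j\in\Z}b_jz_a^j\Bigl(\frac{dz_a}{z_a}\Bigr)^m .
\end{equation}
The value of $\trop\sigma$ at distance $y$ from $v$ is $h(v)+\min_j(\val b_j+jy)$. So, for $\sigma\in\M_h$,
\[
\val b_j\ge\max\{0,(s(a)-j)\ell_e\}.
\]
The reduction of $\sigma$ on $C_v$ is therefore a section of $L_{h,v}$, and $x_a$ is the reduction of $b_{s(a)}$. The substitution $z_a=t^{\ell_e}/z_{\bar a}$ gives~\eqref{eq:glue}. Moreover, $x_a\ne0$ if and only if $\trop\sigma=h$ along $e$.

Two consequences follow. If $h$ is realizable, no $x_a$ vanishes identically on $W_h$. And a minimum of finitely many realizable functions is realizable, by a general $\kk$-linear combination of the given sections.

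\subsection{Lattices and tilings}\label{sec:lattices}
Since $\K$ is spherically complete with value group $\R$, every norm on $\HH$ has an orthonormal basis~\cite[\S2.4.4]{BGR}. So, for each $h\colon V\to\R$, the module $\M_h$ is free of rank $n$, and a basis of it reduces to a basis of $W_h$. Let $\nu(h)$ be the valuation of the determinant of such a basis with respect to a basis of $\M_0$.

Choose for each $j$ a basis of $\HH$ which is orthonormal for the valuation at $v_j$. Expand $\det(\sigma_i(q_j))$ in products of members of these bases, one factor for each $q_j$. The reductions of the products are linearly independent on $\prod_jC_{v_j}$. Hence $\tau(\alpha)$ is the least valuation of a coefficient, and it is attained whenever the $q_j$ have general reductions. Computing the determinant in a basis of $\M_h$, we get
\begin{equation}\label{eq:legendre}
\tau(\alpha)\ge\langle\alpha,h\rangle-\nu(h).
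\end{equation}
Equality holds if and only if no nonzero element of $W_h$ vanishes at $n$ general points, $\alpha(v)$ of them on each $C_v$. Such an $\alpha$ exists, because $\dim W_h=n$. So this property characterizes $\cB_h$. Taking $h=0$, we see that the minimum of $\tau$ is zero.

By Rado's theorem on independent transversals~\cite{Rado}, $\alpha\in\cB_h$ if and only if, for each $I\subseteq V$, the projection of $W_h$ to the components in $I$ has dimension at least $\alpha(I)$. This is a convex condition, so $\cB_h$ contains every lattice point of $P_h$. The $P_h$ are by definition the cells of the regular subdivision defined by $\tau$ on the simplex $\{q\in\R^V_{\ge0}\mid\sum q(v)=n\}$.

\begin{lemma}\label{lem:hat}
For $h\colon V\to\R$, the function $\hat h=\min_{\sigma\in\M_h}\trop\sigma$ is realizable. For each $\alpha\in\cB_h$, it is given by~\eqref{eq:hhat} with $\tau$ in place of $\delta$. If $P_h$ has full dimension, then $\hat h$ extends $h$, the space $W_{\hat h}$ projects isomorphically onto $W_h$, and $\cB_h\subseteq\cB_{\hat h}$.
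\end{lemma}

\begin{proof}
The function $\hat h$ is the minimum of the tropicalizations of any basis of $\M_h$, so it is realizable. For general points $q_j$ as above, $\M_h$ has a basis $\sigma'_1,\dots,\sigma'_n$ with $\sigma'_j(q_j)=t^{h(v_j)}$ and $\sigma'_j(q_i)=0$ for $i\ne j$. Cramer's rule gives
\[
\trop\sigma'_j(x)=h(v_j)+\tau(\alpha-v_j+x)-\tau(\alpha)
\]
if the $q_j$ are general enough for the given $x$. This proves the formula. If $P_h$ has full dimension, each $v\in V$ lies in the support of some element of $\cB_h$. So $W_h$ has a nonzero projection to each component, that is, $\hat h=h$ on $V$. Then $\M_{\hat h}=\M_h$, and the remaining assertions follow.
\end{proof}

\begin{lemma}\label{lem:gen}
A generic smoothing remains generic when $G$ is subdivided.
\end{lemma}

\begin{proof}
Inserting a vertex in $e$ replaces $\rho_e$ by two points on a new projective line and two leading coefficients, from which $\rho_e$ can be recovered. The group $\mathrm{PGL}_2$ acts transitively on the triples formed by two distinct points and a nonzero tangent vector at the first. Enlarge $\kk$, and change the coordinate on the new line by a generic element of this group. The transcendence degree of the first-order data increases by three, as required. Enlarging $\kk$ does not change $\tau$, and only extends scalars in $W_h$.
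\end{proof}

\section{Residue conditions}

We use the residue theorem in the following form; see~\cite[Thm.~3.1.1]{TT}. Let an analytic $1$-form be given on the part of $\X$ lying over the open star of a vertex $v$, and let $c(a)$ be its coefficient of $dz_a/z_a$. Then $\sum_{a\in\E_v}c(a)=0$. Note also that $c(\bar a)=-c(a)$ when both are defined.

\begin{prop}\label{prop:incl}
For every smoothing and every rational function $h$, we have $W_h\subseteq\Wexp_h$.
\end{prop}

\begin{proof}
Let $\sigma\in\M_h$. We checked the gluing conditions in Section~\ref{sec:red}. If $m=1$, the residues $c(a)$ of $\sigma$ form a flow with $\partial c=0$. For $a\in\E_v$, the element $t^{-h(v)}c(a)$ is the coefficient $b_0$ of~\eqref{eq:laurent}, and it reduces to the residue at $p^a$. This gives~\eqref{eq:res1}.

Let $m\ge2$, and let $B_Z$ be a ball of radius $r$. We may assume that $h=0$ on $Z$. The part $\mathbf B$ of $\X$ lying over $B_Z$ has one end for each $a\in A_Z$, the annulus $|t^{\ell_a}|<|z_{\bar a}|<1$. Fill in this annulus to the disk $|z_{\bar a}|<1$. We obtain a smooth proper curve $\mathbf Y\supset\mathbf B$, whose genus is that of $B_Z$, namely one.

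Let $\eta$ be a nonzero regular $1$-form on $\mathbf Y$. It has no zeros, and its norm is constant along $Z$. On each open disk in the complement of $Z$, it is a unit times the differential of a coordinate. So we can scale it to have $\trop\eta=\dist(Z,\cdot)$ on $B_Z$, and then it reduces to a nonzero multiple of $\bar\eta$. Scale it further so that it reduces to $\bar\eta$. On the disk attached at $a\in A_Z$, it is a unit times $dz_{\bar a}$. This means that
\[
\eta=t^r\gamma_a\Bigl(1+\sum_{i\ge1}e_i\,(t^{\ell_a}/z_a)^i\Bigr)\frac{dz_a}{z_a^2},
\]
where $\val e_i\ge0$ and $\gamma_a$ is a unit reducing to $c_a$.

The product $\sigma\eta^{1-m}$ is an analytic $1$-form on $\mathbf B$. In the notation of~\eqref{eq:laurent}, where now $h(v)=mr$, its coefficient of $dz_a/z_a$ is
\[
t^r\gamma_a^{1-m}\Bigl(b_{1-m}+\sum_{i\ge1}b_{1-m+i}\,e'_i\,t^{i\ell_a}\Bigr),\qquad\text{with }\val e_i'\ge0.
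\]
Adding the residue theorem over the vertices of $B_Z$, we see that these coefficients have sum zero. Divide by $t^r$ and reduce. Since $b_{1-m}$ reduces to $u_a$, we obtain~\eqref{eq:res2}.
\end{proof}

The coefficient $u_a$ does not change when $z_a$ is replaced by $z_a+\epsilon z_a^2+\cdots$, because $dz_a^m/z_a^{2m}$ changes only by a factor $1+O(z_a^2)$. Hence $\Wexp_h$ depends only on the curves $C_v$, the slopes and levels of $h$, and the first-order data.

\begin{lemma}\label{lem:G}
Let $m=1$. The space $\cG_h$ has dimension $b_1(G)$. Its elements vanish on the arrows with $s(a)>0$, have sum zero on each $\E_v$, and take opposite values on the two arrows of a horizontal edge. If the coordinates indexed by $S\subseteq\E$ form a basis of the dual of $\cG_h$, then $\sum_v(g_v+|S\cap\E_v|)\,v$ is a break divisor that maximizes $\langle\,\cdot\,,h\rangle$.
\end{lemma}

\begin{proof}
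Let $h_e$ be the larger of the values of $h$ at the ends of $e$. The flows in the definition of $\cG_h$ are the cycles with $\val c_e\ge h_e$ for all $e$. So $\cG_h$ is isomorphic to the reduction of the cycle space after its $e$-th coordinate has been multiplied by $t^{-h_e}$. The coordinate of an arrow is zero if $s(a)>0$, and is the $e$-th coordinate, up to sign, otherwise. This gives the first two assertions.

The cycle space is defined over $\mathbb Q$, and its nonzero Pl\"ucker coordinates are indexed by the complements of the spanning trees. After scaling, those that survive the reduction are indexed by the complements on which $\sum h_e$ is largest. Thus $S$ lies over such a complement, with one arrow on each edge, and the tail of that arrow is an end where $h=h_e$.
\end{proof}

\section{Expected limits}

Fix a generic smoothing, a realizable function $h$, and an adapted graph $G$. We prove that $\Wexp_h$ has dimension $n$.

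\subsection{Removing the balls}
Let $V^\circ$ and $E^\circ$ be the sets of vertices and edges that do not meet any ball. On the components in a ball $B_Z$, the sheaves $L_{h,v}$ have degree zero, and the solutions of the gluing conditions are the multiples $\lambda_Z\bar\eta^m$. The gluing conditions along $A_Z$ read
\begin{equation}\label{eq:lambda}
x_a=\lambda_Zc_a^m\qquad\text{for all }a\in A_Z.
\end{equation}
Eliminating $\lambda_Z$ from~\eqref{eq:lambda} and adding~\eqref{eq:res2}, we get $|A_Z|$ equations, which we call the \emph{ball equations}. So, for $m\ge2$, the space $\Wexp_h$ is the subspace of $\bigoplus_{v\in V^\circ}H^0(L_{h,v})$ defined by the gluing conditions on $E^\circ$ and the ball equations.

The number of these equations is the expected one:
\begin{equation}\label{eq:count}
\sum_{v\in V^\circ}\chi(L_{h,v})-|E^\circ|-\sum_Z|A_Z|=n\qquad(m\ge2).
\end{equation}
Indeed, $\sum_{v\in V}\chi(L_{h,v})-|E|=n$. Since a ball has genus one, the sum of $1-g_v$ over its vertices equals the number of edges with both ends in it.

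\subsection{A larger space}
For $v\in V^\circ$, drop the prescribed zeros and put
\[
L_v^+=\omega_{C_v}^{\otimes m}\Bigl(\sum_{a\in\E_v}k_ap^a\Bigr),\qquad k_a=\max\{0,m-s(a)\}.
\]
Define $W^+\subseteq\bigoplus_{v\in V^\circ}H^0(L_v^+)$ by~\eqref{eq:res1} if $m=1$, and by the horizontal gluing conditions and the ball equations if $m\ge2$. Then $\Wexp_h$ is obtained from $W^+$ by imposing, for each arrow $a$ on $E^\circ$ with $s(a)>0$, a zero of order $\max\{0,s(a)-m\}$ at $p^a$ and the gluing condition. Let $D$ be the total number of these conditions.

\begin{prop}\label{prop:plus}
The space $W^+$ has dimension $n+D$.
\end{prop}

\begin{proof}
Let $m=1$, so that $D=\sum_e|s_e|$. On each component, any residues with sum zero can be prescribed at the allowed poles. By Lemma~\ref{lem:G}, the residue map $W^+\to\cG_h$ is therefore onto. By Riemann--Roch, its kernel has dimension $\sum_vg_v+\sum_e|s_e|$. So $\dim W^+=g+D$.

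Let $m\ge2$. Let $D_v$ be the divisor on $C_v$ with coefficient $1$ at the horizontal branches and $2$ at the branches in the sets $A_Z$. The equations of $W^+$ involve only the restrictions of the sections to the $D_v$, and they are independent as equations on these restrictions. By~\eqref{eq:count} and Serre duality, $\dim W^+-(n+D)$ is the dimension of the space of tuples
\[
\theta_v\in H^0\bigl(C_v,\ \omega_{C_v}(D_v)\otimes(L_v^+)^{-1}\bigr),\qquad v\in V^\circ,
\]
whose residue pairing with every solution of the equations on the $D_v$ is zero. We must show that such a tuple vanishes.

Put $w_v=2g_v-2+\deg D_v$. Let $k_v$ be the sum of the $k_a$ over the arrows of $\E_v$ whose branch is not in $D_v$. The bundle containing $\theta_v$ has degree
\[
w_v-\deg L_v^+=-(m-1)w_v-k_v.
\]
Since $h$ is realizable, $\deg L_v^+\ge\deg L_{h,v}\ge0$. The left side is thus negative if $w_v<0$. The right side is negative if $w_v>0$, or if $w_v=0$ and $k_v>0$. So $\theta_v\ne0$ forces $w_v=k_v=0$, and then $\theta_v$ has no zeros. In this case $\deg L_{h,v}$ is the sum of the nonpositive numbers $m-s(a)$ over the branches not in $D_v$. Hence $s(a)=m$ at all those branches. The equation $w_v=0$ leaves three cases.

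\smallskip
$\bullet$ We have $g_v=1$ and $D_v=0$. Then $v$ is a core with $r_v(h)>0$, which contradicts $v\in V^\circ$.

\smallskip
$\bullet$ We have $g_v=0$, and $D_v$ consists of two horizontal branches. The pairing condition shows that $\theta$ is nonzero across each horizontal node, so the neighbors are of the same kind. We obtain a horizontal circuit $Z$ in $V^\circ$ with $r_Z(h)>0$, again a contradiction.

\smallskip
$\bullet$ We have $g_v=0$ and $D_v=2p^a$, with $a\in A_Z$. Pair $\theta$ with the solutions in which all the $x_b$ vanish and the $u_b$ satisfy~\eqref{eq:res2}. This shows that the leading coefficients of $\theta$ at the points $p^b$, for $b\in A_Z$, are proportional to the $c_b^{1-m}$. So they are all nonzero, and every boundary vertex of $B_Z$ is of the same kind as $v$: it has genus zero, it lies on one arrow of $A_Z$, and $h$ has slope $m$ along its other arrows. But then the ball can be enlarged, contradicting the definition of $r_Z(h)$.
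\end{proof}

\subsection{General position}

\begin{prop}\label{prop:equal}
We have $W_h=\Wexp_h$. If $m\ge2$, then $H^1(L_{h,v})=0$ for all $v\in V^\circ$.
\end{prop}

\begin{proof}
The space $W^+$ does not involve the points $p^a$ with $a$ on $E^\circ$ and $s(a)>m$, nor the $\rho_e$ for the vertical edges $e\in E^\circ$. By Lemma~\ref{lem:gen}, these data are independent generic parameters over a field of definition of $W^+$. We impose the $D$ conditions in turn, first the zeros and then the gluings. At each stage, the current space $U$ contains $W_h$ by Proposition~\ref{prop:incl}. It is defined over an algebraically closed field $\kk_1$ over which the next parameter is transcendental.

Consider a zero of order $j$ at $p^a\in C_v$. In characteristic zero, the projection $U_v$ of $U$ has finitely many ramification points, all defined over $\kk_1$. So its vanishing sequence at $p^a$ is $0,1,\dots,\dim U_v-1$. The projection of $W_h$ is nonzero and vanishes to order $j$ at $p^a$. Hence $j<\dim U_v$, and the dimension drops by $j$.

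Consider the gluing along a vertical edge $e$. In local parameters defined over $\kk_1$, it has the form $x'=\rho^{\,s}x''$. Here $s\ne0$, the scalar $\rho$ represents $\rho_e$, and $x',x''$ are linear forms on $U$ defined over $\kk_1$. Neither form is zero, because $h$ is realizable. As $\rho^s\notin\kk_1$, the equation is nontrivial, and the dimension drops by one.

Proposition~\ref{prop:plus} now gives $\dim\Wexp_h=n$, so $W_h=\Wexp_h$. Finally, for $m\ge2$, counting equations with~\eqref{eq:count} gives $\dim\Wexp_h\ge n+\sum_{v\in V^\circ}h^1(L_{h,v})$.
\end{proof}

\section{Limit pluricanonical series}

We keep the hypotheses of the previous section. The step that remains is the following.

\begin{prop}\label{prop:tight}
If $\alpha\in\cB_h$, then $\delta(\alpha)=\langle\alpha,h\rangle-\Phi(h)$.
\end{prop}

Choose $n$ general points, $\alpha(v)$ of them on each $C_v$. By Proposition~\ref{prop:equal}, the equations of $\Wexp_h$ and the vanishing at these points have no common nonzero solution. We will construct a flow as in Proposition~\ref{prop:dual}, using one remark about square linear systems. If the system is nonsingular and some of its equations are written as sums of terms, then we can keep a single term of each such equation so that the system remains nonsingular. This is the multilinearity of the determinant.

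\subsection{Proof for $m=1$}
On $W^+$, the $D$ conditions and the $n$ vanishings form a nonsingular square system. Keep one of the two terms $x_a,x_{\bar a}$ of each vertical gluing equation. For $s(a)>0$, put $f(a)=s(a)$ if $x_a$ is kept, and $f(a)=s(a)-1$ if $x_{\bar a}$ is kept. Put $f=0$ on horizontal edges.

Let $W'\subseteq W^+$ be the subspace of tuples with a pole of order at most $1+f(a)$ at $p^{\bar a}$, for all $a$ with $s(a)>0$. As in Proposition~\ref{prop:plus}, the residue map $W'\to\cG_h$ is onto. Its kernel is $\bigoplus_vU_v$, where
\[
\dim U_v=g_v-\sum_{a\in\E_v,\ s(a)<0}f(a).
\]
Let $Q_v$ be the restriction of $\omega_{C_v}$ to the divisor formed by the $\alpha(v)$ chosen points and the points $p^a$ with $s(a)>0$, the latter with multiplicity $f(a)$. The modified system says that $W'\to\bigoplus_vQ_v$ is injective. Both sides have dimension $g+\sum_e|f_e|$, so we obtain an isomorphism
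\[
\cG_h\longrightarrow\bigoplus_vQ_v/U_v,\qquad\dim Q_v/U_v=\alpha(v)+\partial f(v)-g_v.
\]
Its $v$-th component depends only on the coordinates indexed by $\E_v$. By the Cauchy--Binet formula, there is a set $S\subseteq\E$ with $|S\cap\E_v|=\dim Q_v/U_v$ for all $v$, whose coordinates form a basis of the dual of $\cG_h$. By Lemma~\ref{lem:G}, $\alpha+\partial f$ is a break divisor maximizing $\langle\,\cdot\,,h\rangle$. So Proposition~\ref{prop:dual}(1) applies. \qed

\subsection{Proof for $m\ge2$}
Take as unknowns the sections of $L_{h,v}$ for $v\in V^\circ$, and the scalars $\lambda_Z$. The equations are the gluing conditions on $E^\circ$, the conditions~\eqref{eq:lambda} and~\eqref{eq:res2}, and the $n$ vanishings. Vanishing at a point in $B_Z$ means $\lambda_Z=0$. By~\eqref{eq:count} and Proposition~\ref{prop:equal}, this system is square and nonsingular. In particular, $\alpha$ has at most one chip in each ball.

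First keep a single term in each equation other than the horizontal gluings. This gives a nonsingular system $\mathcal S_1$. Then do the same for the horizontal gluings, obtaining a nonsingular system $\mathcal S_2$. It is block diagonal, with a square block for each $v\in V^\circ$ and a block of size one for each $\lambda_Z$.

\smallskip
\emph{The flow outside the balls.} For an arrow $a$ with tail $v\in V^\circ$, let $j_a$ be the number of the terms $x_a$ and $u_a$ that are kept in $\mathcal S_2$. Put
\[
f(a)=s(a)-\tfrac12+j_a .
\]
On $E^\circ$ we have $j_a+j_{\bar a}=1$, so $f(\bar a)=-f(a)$ and $\varepsilon_e=0$. The block at $v$ is square, which means that
\[
\alpha(v)+\sum_{a\in\E_v}j_a=\chi(L_{h,v})=m\kappa(v)-\sum_{a\in\E_v}s(a)+1-g_v .
\]
This is the equation $\partial f(v)=\mu\kappa(v)-\alpha(v)$.

\smallskip
\emph{The flow inside a ball.} Let $B_Z$ have radius $r$. From~\eqref{eq:res2} we kept one term $u_{a_1}$. Let $\pi_1$ be the path in the ball from $Z$ to the boundary that ends with $\bar a_1$. If $\alpha$ has a chip in $B_Z$, then $x_a$ is kept for all $a\in A_Z$; let $\pi_0$ be the shortest path from $Z$ to the chip. Otherwise, $x_a$ is kept for all $a\in A_Z$ except one arrow $a_0$; let $\pi_0$ be the path from $Z$ that ends with $\bar a_0$. On $B_Z\smallsetminus Z$, in the direction away from $Z$, put
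\[
f=\mu+\mathbf 1_{\pi_0}-\mathbf 1_{\pi_1}.
\]
This agrees with the previous definition on $A_Z$. If $Z$ is a circuit, orient it. Put $f=\frac12$ on the arc from the origin of $\pi_1$ to that of $\pi_0$, and $f=-\frac12$ on the rest. Then $\partial f=\mu\kappa-\alpha$ on $B_Z$ as well.

Let $y$ be the length of $\pi_0\cap\pi_1$. In the ball, $\varepsilon$ equals $1$ on $\pi_1\smallsetminus\pi_0$ and $0$ elsewhere. So the ball contributes $r-y$ to $\sum\ell_e\varepsilon_e$. We claim that $d_Z(f)\le y$. This is clear if $y<r$, since $f=\mu-1$ on $\pi_1$ beyond distance $y$.

If $y=r$, then $a_0=a_1$. Suppose that $d_Z(f)>r$, and let $v$ be the tail of $a_0$. Then $g_v=0$, $\alpha(v)=0$, and $f(a)=\mu$ for every other $a\in\E_v$. For these arrows $s(a)-m+j_a=0$, and none of them enters a ball. The block at $v$ therefore asks for an $m$-differential on $\mathbb P^1$ which is regular away from $p^{a_0}$, has a pole of order at most $2m$ there, and satisfies $u_{a_0}=0$. The differential $dz^m/z^{2m}$, for a global coordinate $z$ vanishing at $p^{a_0}$, is a nonzero solution. This contradiction proves the claim.

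\smallskip
\emph{The other cores.} It remains to show that $d_Z(f)=0$ when $r_Z(h)=0$. Suppose that $d_Z(f)>0$. Then $\alpha$ vanishes on $Z$, and $f=\mu$ on every arrow leaving $Z$.

If $Z$ is a circuit, it follows that $f$ is constant along it. Orient $Z$ so that this constant is positive. By construction, $f$ has the sign of $s$ on every vertical edge. So $s\ge0$ along $Z$, and hence $h$ is constant on $Z$.

In either case, $Z$ does not meet any ball, since the only horizontal edges and the only vertex of positive genus in a ball are those of its own core. The edges leaving $Z$ have positive slope, because $\mu\ge\frac32$. So $Z$ indexes a block of $\mathcal S_1$. That block asks for a regular section of the $m$-th power of the dualizing sheaf of the genus one subcurve $Z$. It has a nonzero solution, a contradiction.

\smallskip
Adding the contributions, we find that $\sum\ell_e\varepsilon_e+\sum d_Z(f)\le\sum r_Z(h)$. So Proposition~\ref{prop:dual}(2) applies. \qed

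\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Choose $G$ so that $V$ contains the support of the given divisor. Let $P_h$ be a cell of full dimension. By Lemma~\ref{lem:hat}, $\hat h$ is realizable and $\cB_h\subseteq\cB_{\hat h}$. For $\alpha\in\cB_h$, equality in~\eqref{eq:legendre}, Lemma~\ref{lem:sub} and Proposition~\ref{prop:tight} give
\[
\tau(\alpha)=\langle\alpha,h\rangle-\nu(h),\qquad\delta(\alpha)=\langle\alpha,h\rangle-\Phi(\hat h).
\]
So $\tau-\delta$ is constant on the lattice points of each such cell. These cells cover the simplex, which is connected, and two cells that meet have a common vertex. Hence $\tau-\delta$ is constant. Both functions have minimum zero, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Combine Proposition~\ref{prop:equal}, Lemma~\ref{lem:hat} and Theorem~\ref{thm:cost}.
\end{proof}

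\begin{proof}[Proof of Corollary~\ref{cor:W}]
Make $x$ a vertex, and choose $h$ with $nx\in\cB_h$. Then $W_h$ projects injectively to $C_x$. The Wronskian of a basis of $\M_h$, divided by $t^{nh(x)}$, reduces on $C_x$ to the Wronskian of this projection, which is nonzero in characteristic zero. This gives the last assertion. It also shows that the Wronskian of a basis of $\M_0$ has valuation $nh(x)-\nu(h)=\delta(nx)$ at $x$. The other assertions follow from the slope formula: the divisor of a section $\sigma$ of $\omega^{\otimes N}$ tropicalizes to $N\kappa+\dv(\trop\sigma)$; see~\cite{TT,AGR}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
By the slope formula, the divisor lifts if and only if $h$ is realizable. In that case $h=\hat h$ for an adapted graph, and Lemma~\ref{lem:hat} writes $h$ in the required form. Conversely, fix $\gamma$. Expand $\det(\sigma_i(q_j))$ in orthonormal bases at the $n-1$ points of $\gamma$, as in Section~\ref{sec:lattices}. The coefficients are finitely many elements of $\HH$, evaluated at the last point. The minimum of their tropicalizations is $x\mapsto\tau(\gamma+x)$. So this function is realizable, and so is any finite minimum of translates of such functions.
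\end{proof}

\section{Fan structure on the cone of edge lengths}

In this section $G$ is the stable graph, and divisors are supported on its vertices.

\subsection{Newton polyhedra}
Choose an \'etale chart $U\to\Mbar_g$ near a point of the stratum of $G$, with boundary $\prod_et_e=0$, where $t_e$ is the smoothing parameter of the node $e$. We may assume that the locus $S$ where all the $t_e$ vanish is irreducible, that the components of the curves over $S$ are labeled by $V$, and that the $m$-canonical differentials have a basis $\sigma_1,\dots,\sigma_n$ over $U$.

For $\alpha=v_1+\dots+v_n$, let $S_\alpha$ be the family over $S$ of $n$-tuples of smooth points, the $j$-th on the component $v_j$. It is irreducible. In the $n$-th fiber power of the smooth locus of the universal curve, it is cut out locally by the $t_e$. The determinant $\Delta_\alpha=\det(\sigma_i(q_j))$ is a section of a line bundle near $S_\alpha$.

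Expanding $\Delta_\alpha$ in the $t_e$ at the generic point of $S_\alpha$ gives a Newton polyhedron. For $\ell\in\R^E_{\ge0}$, let $w_\ell(\Delta_\alpha)$ be the minimum of $\langle\ell,\cdot\rangle$ on it. This is the monomial valuation of $\Delta_\alpha$ with weights $\ell$; see~\cite[\S3]{JM}. For $\ell\in\R^E_{>0}$, the terms of least weight form the initial form $\operatorname{in}_\ell\Delta_\alpha$, a polynomial in the $t_e$ with coefficients regular on $S_\alpha$.

A smoothing with lengths $\ell$ is a $\K$-point of $U$ with $t_e=\rho_et^{\ell_e}+\cdots$, reducing to a point $X\in S$. Substituting, we get $\tau(\alpha)\ge w_\ell(\Delta_\alpha)$. Equality holds if and only if
\begin{equation}\label{eq:nondeg}
(\operatorname{in}_\ell\Delta_\alpha)(X,\rho)\ \text{ is not identically zero on }\textstyle\prod_jC_{v_j}.
\end{equation}
This is a nonempty open condition on $(X,\rho)\in S\times\Gm^E$. After enlarging $\kk$, the first-order data of generic smoothings are dense, so some generic smoothing satisfies it. Theorem~\ref{thm:cost} yields
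\begin{equation}\label{eq:newton}
w_\ell(\Delta_\alpha)=\delta(\alpha;\ell).
\end{equation}
In particular, $\delta(\alpha;\cdot)$ extends to a concave, integral, piecewise linear function on $\R^E_{\ge0}$.

\subsection{Proof of Theorem~\ref{thm:fan}}
Assertion (2) was just proved. The fan $\Sigma(G)$ is obtained from the common refinement of the normal fans of the Newton polyhedra by pulling back, on each cone, the secondary fan of the simplex under the linear map $\ell\mapsto\delta(\,\cdot\,;\ell)$. So it is a rational fan, invariant under the automorphisms of $G$.

Let $T\subseteq E$, and let $\pi\colon G\to G/T$ be the contraction. If $\ell$ vanishes exactly on $T$, then $w_\ell$ is the monomial valuation along the larger stratum where only the $t_e$ with $e\notin T$ vanish. At its generic point, the $j$-th point is generic on the component $\pi(v_j)$. By~\eqref{eq:newton},
\[
\delta_G(\alpha;\ell)=\delta_{G/T}(\pi_*\alpha;\ell).
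\]
The map $\pi_*$ is onto, and the tilings defined by a function and by its composition with $\pi_*$ determine each other. So $\Sigma(G)$ restricts to $\Sigma(G/T)$ on this face. The moduli space of tropical curves is the cone complex of the toroidal stack $\Mbar_g$~\cite{ACP}. The toric modifications defined by the $\Sigma(G)$ in the charts therefore glue, which proves (1).

Let $C$ be a cone of $\Sigma(G)$ meeting $\R^E_{>0}$, and let $T_C\subseteq\Gm^E$ be the subtorus whose cocharacters span $C$. In the chart, the stratum of $C$ is $S\times\Gm^E/T_C$. A smoothing with $\ell$ in the relative interior of $C$ has the class of $(X,\rho)$ as its limit. The initial forms are the same for all these $\ell$, and they are semi-invariant under $T_C$. So the conditions~\eqref{eq:nondeg}, for all $\alpha$, define a dense open subset of the stratum, over which $\tau=\delta$.

For such a smoothing, the Pl\"ucker vector of $W_h$ has one part for each $\alpha$, the determinant of a basis on $\prod_jC_{v_j}$. By Section~\ref{sec:lattices}, and up to a common scalar, this part is $(\operatorname{in}_\ell\Delta_\alpha)(X,\rho)$ if $\alpha\in\cB_h$, and zero otherwise. Thus $W_h$ depends only on $(X,\rho)$ and the cell $P_h$.

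The torus $T_C$ is generated by the one-parameter subgroups $\xi\mapsto\xi^{\ell'}$, for lattice points $\ell'$ in the relative interior of $C$. Replacing $\rho$ by $\xi^{\ell'}\rho$ multiplies the part indexed by $\alpha$ by $\xi^{\delta(\alpha;\ell')}$. Since $\ell'$ and $\ell$ define the same tiling, $\delta(\,\cdot\,;\ell')$ is affine on $\cB_h$. So $W_h$ is only translated by an element of $\Gm^V$. This proves (3).

For the last assertion, the stratum of a maximal cone of a trivalent graph with vertices of genus zero is a single point. \qed

\subsection{A special smoothing}\label{sec:counter}
Let $m=1$. Consider a stable curve $X$ of genus three with elliptic components $C_v$ and $C_w$ and a rational component $C_u$. Let $C_u$ meet $C_v$ at two nodes $e_1,e_2$, and $C_w$ at one node $e_3$, with branch $p\in C_w$. The positions of the nodes may be general. Take all lengths equal to $1$, and let $h$ have the values $0,1,3$ at $v,u,w$.

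The break divisors are $2v+w$ and $v+u+w$. We find $\delta(3w)=4$ and $\Phi(h)=5$, so equality holds in Proposition~\ref{prop:dual} for $\alpha=3w$. For a generic smoothing, Theorem~\ref{thm:cost} then gives $3w\in\cB_h$. Hence $W_h$ projects onto the three-dimensional space $H^0(C_w,\omega(3p))$.

On the other hand, every such $X$ has an involution $\iota$ that preserves each component, exchanges $e_1$ and $e_2$, and has a quotient of genus zero. On the versal deformation, in suitable coordinates, $\iota$ exchanges $t_1$ and $t_2$ and fixes $t_3$. An arc in the fixed locus with $t_1=t_2=t_3=t$ gives a hyperelliptic smoothing with the same lengths. For it, $\iota$ acts as $-1$ on $\HH$. So the projection of $W_h$ to $C_w$ misses the invariant form $\wp'(z)\,dz$, and it has dimension at most two.

The two smoothings have the same $X$ and $\ell$, and so have their limits in the same stratum of any toroidal modification. Yet their polytopes $P_h$ differ. The function $\eta_{s,\pi}$ that~\cite{AEG} attaches to this $h$ is positive, and \cite[Thms.~8.3 and~8.5]{AEG} assert that $P_h$ is then the same for all smoothings with these lengths. The gap is in the proof of~\cite[Thm.~7.12]{AEG}. The gluings are moved there by a torus which makes each of them general, but not all of them at once. In our example, that torus cannot change the ratio of the leading coefficients at $e_1$ and $e_2$.

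\end{document}
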